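# Open homomorphisms to fundamental groups of hyperbolic polycurves are geometric

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal variety and $Y$ a hyperbolic polycurve over a sub-$p$-adic field $K$. We prove that every open homomorphism $\pi_1(X)\to\pi_1(Y)$ over $G_K$ is induced by a unique morphism $X\to Y$. There is no hypothesis on dimensions, properness, the kernel, or cohomology.

## 1. Introduction

A field is *sub-$p$-adic* if it embeds in a finitely generated extension of $\mathbb Q_p$. Varieties are separated, geometrically integral and of finite type. We write $\Pi_X=\pi_1(X)$ and $\Delta_X=\pi_1(X_{\bar K})$. Homomorphisms are continuous.

A *hyperbolic curve* over $S$ is the complement of a finite étale divisor of degree $r$ in a smooth proper family of geometrically connected curves of genus $g$, with $2g-2+r>0$. A *hyperbolic polycurve*, or elementary anabelian variety, is an iterated fibration in hyperbolic curves.

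### Previous results

Let $Y$ be a hyperbolic polycurve over a sub-$p$-adic field $K$.

* If $\dim Y=1$, Mochizuki [M, Theorem A] proved that open homomorphisms $\Pi_X\to\Pi_Y$ over $G_K$ come from morphisms.
* Hoshi [H] identified dominant morphisms to $Y$ with "poly-nondegenerate" homomorphisms. He also treated open homomorphisms with topologically finitely generated kernel when $\dim Y=2$, and proved the Isom-conjecture in dimension at most 4.
* Schmidt and Stix [SS] proved the Isom-conjecture for strongly hyperbolic Artin neighbourhoods over fields finitely generated over $\mathbb Q$.
* Carlson [C] proved the Isom-conjecture for all hyperbolic polycurves. For $Y$ proper and $X$ a smooth proper $K(\pi,1)$, he identified dominant morphisms with open homomorphisms that are injective on $\mathbb Q_\ell$-cohomology for all $\ell$ and on all open subgroups. He also gave a homotopy-theoretic version.

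All these results produce dominant morphisms. When $\dim Y\ge2$, many open homomorphisms come from non-dominant morphisms, for instance from hyperplane sections. For $\dim Y=2$, Nagamachi [N] stated the expectation that every open homomorphism comes from a morphism. He proved it *assuming the section conjecture* over one-variable function fields over $K$.

### New results

We prove this statement unconditionally and in every dimension.

**Theorem A.** *Let $K$ be sub-$p$-adic, $X$ a normal variety and $Y$ a hyperbolic polycurve over $K$. Every open homomorphism $\Pi_X\to\Pi_Y$ over $G_K$ is, up to $\Delta_Y$-conjugacy, induced by a unique $K$-morphism $X\to Y$.*

We deduce it from a case of the section conjecture for families. Let $C\to S$ be a hyperbolic curve over a normal variety. Let $\Delta$ be either the fundamental group of a geometric fibre or its maximal pro-$p$ quotient. The corresponding quotient $\Pi$ of $\Pi_C$ lies in an exact sequence
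$$1\to\Delta\to\Pi\to\Pi_S\to1.\tag{1}$$
A section $s$ of (1) gives a conjugation action $\rho:\Pi_S\to\operatorname{Aut}(\Delta)$. Call $s$ **large** if there is an open subgroup $\Delta^\circ\subset\Delta$ such that $\rho(\Delta_S)$ contains conjugation by every element of $\Delta^\circ$.

**Theorem B.** *Over a sub-$p$-adic field, every large section of (1) is, up to $\Delta$-conjugacy, induced by a unique section of $C\to S$.*

For constant families, Theorem B gives Mochizuki's Hom-theorem for varieties, including its pro-$p$ form.

**Corollary C.** *Let $K,X,Y$ be as in Theorem A.*

1. *If $X$ is also a hyperbolic polycurve, then $\operatorname{Isom}_K(X,Y)\to\operatorname{Isom}_{G_K}(\Pi_X,\Pi_Y)/\Delta_Y$ is bijective.*
2. *Let $X$ be smooth and proper, let $Y$ be proper of dimension $n$, and fix one prime $\ell$. An open homomorphism over $G_K$ comes from a dominant morphism if and only if $H^{2n}(\Delta_Y,\mathbb Q_\ell)\to H^{2n}(X_{\bar K},\mathbb Q_\ell)$ is nonzero.*

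Part 1 is Carlson's main theorem. Part 2 sharpens his dominance criterion: one class and one prime suffice, and no covers are needed.

### Method

After reducing to a $p$-adic field, we attach to $s$ a tower of curves $C_n\to S$ and local systems $E_n$ on $C_n$. The stalk of $E_n$ at $y$ is the Kummer extension of "$y-s$". We show that $E_n$ is de Rham and splits at some point of each rational fibre. This gives a formal solution of an algebraic differential equation on $C_n$. Largeness implies that a solution lifts in at most one way through the tower, and this forces it to be algebraic.

The use of nilpotent quotients, points of degree prime to $p$ and Hodge–Tate convergence goes back to [M]. The Picard group argument in §4 is that of Saïdi's good sections [Sa]. Bresciani [Br] proved that a non-geometric section of a proper hyperbolic $p$-adic curve has a neighbourhood of index divisible by $p$. In the profinite case his theorem could replace Proposition 4.3, which we prove directly. The differential equation is in the spirit of Manin's and Buium's proofs of the Mordell conjecture over function fields.

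## 2. Results used

Throughout, $k$ is a finite extension of $\mathbb Q_p$. A profinite group is *slim* if its open subgroups have trivial centralizer.

**(F1)** For a hyperbolic polycurve over a connected normal noetherian separated $\mathbb Q$-scheme, the homotopy sequence is short exact, and the fundamental group of a geometric fibre is slim [H, Proposition 2.4]. The pro-$p$ geometric fundamental group of a hyperbolic curve is also slim [MT, Proposition 1.4].

**(F2)** Distinct rational points of a hyperbolic curve over a sub-$p$-adic field give non-conjugate sections of its geometrically pro-$p$ fundamental group [M, Theorem C].

**(H1)** [LZ; DLLZ, Theorem 1.1 and §4.1] A $\mathbb Q_p$-local system on a smooth $k$-variety $Z$ is de Rham if one closed stalk is. There is a tensor functor $\mathcal D$ from de Rham local systems to algebraic vector bundles with an integrable connection and a filtration by subbundles. It commutes with pullback and is Fontaine's $D_{\rm dR}$ at closed points. In particular it is exact, and strict for the filtrations. The comparison theorem gives
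$$\dim_{\mathbb Q_p}H^0(Z_{\bar k},L)=\dim_kH^0_{\rm dR}(Z,\mathcal DL).$$
We abbreviate $\mathrm{Fil}^0$ to $\mathrm{Fil}$.

**(H2)** ([Sh], in the form of [BS, Theorem 3.22].) Let $L$ be de Rham on a closed polydisc $U$ over $k$, and suppose $\mathcal DL$ has a horizontal basis. For $y_0,y\in U(k)$, parallel transport $D_{\rm dR}(L_{y_0})\to D_{\rm dR}(L_y)$ is induced by an isomorphism of the $(\varphi,N,G_k)$-modules $D_{\rm pst}$. In particular it preserves $D_{\rm cris}^{\varphi=1}$.

**(H3)** [P] Let $Z$ be a smooth $k$-variety with base point $z\in Z(k)$. Every finite-dimensional $G_k$-subrepresentation of the ring of functions on the $p$-adic pro-algebraic completion of $\Delta_Z$ is de Rham.

Consequently, for a $\mathbb Q_p$-representation $r:\Pi_Z\to GL(L)$, the span of $r(\Delta_Z)$ in $\operatorname{End}(L)$ is de Rham, where $G_k$ acts by conjugation through $z$. Indeed, its dual is the space of matrix coefficients of $r|_{\Delta_Z}$.

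**(H4)** [BK, §3, especially Example 3.11] Put $H^1_g(k,V)=\ker\big(H^1(k,V)\to H^1(k,V\otimes B_{\rm dR})\big)$. For $V$ de Rham, this group classifies de Rham extensions of $\mathbb Q_p$ by $V$. If $V=V_pJ$ for an abelian variety $J/k$, then:

* the Kummer map $\kappa$ identifies $J(k)\otimes\mathbb Q$ with $H^1_g(k,V)$;
* $D_{\rm cris}(V)^{\varphi=1}=0$;
* $\dim\mathrm{Fil}\,D_{\rm dR}(V)=\dim J$.

**(H5)** [S1, §6; S2, §3] For a smooth rigid space $U$ over $k$, or over a complete algebraically closed extension of $k$, one has $R^1\nu_*\hat{\mathcal O}(1)=\Omega^1_U$. Here $\nu$ is the projection from the pro-étale site to the étale site. The resulting $\mathcal O(U)$-linear map
$$\mathrm{HT}:H^1(U_{\text{proét}},\hat{\mathcal O}(1))\to H^0(U,\Omega^1)$$
sends Kummer classes to logarithmic derivatives. It commutes with pullback and with extension of the base field. Over $k$ it is injective, because $\nu_*\hat{\mathcal O}(1)=0$. For a smooth proper curve $Z/k$ with Jacobian $J$, it induces the Hodge–Tate isomorphism $\operatorname{Hom}_{G_k}(T_pJ,\mathbb C_p(1))\cong H^0(Z,\Omega^1)$.

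## 3. The tower, and reduction to a $p$-adic field

Let $s$ be a large section and put $F=K(S)$. Uniqueness in Theorem B is (F2) over the sub-$p$-adic field $F$. We must prove that $s$ is *geometric*, that is, induced by a section of $C\to S$.

Choose characteristic open subgroups $N_0\supset N_1\supset\cdots$ of $\Delta$ with trivial intersection. Let $C_n^\circ\to C$ be the cover defined by $N_n\,s(\Pi_S)$. By Abhyankar's lemma it is a hyperbolic curve over $S$, and its smooth compactification $\pi:C_n\to S$ is finite over the compactification $\bar C$ of $C$.

Cuspidal inertia groups in $\Delta$ are infinite, so the ramification indices at any cusps tend to infinity with $n$. By Riemann–Hurwitz we may assume that every $C_n$ has genus at least 2.

By compactness, $\sigma\in C(S)$ induces $s$ if and only if it lifts to every $C_n^\circ(S)$. The same holds after base change.

**Lemma 3.1.** *No nontrivial element of $\Delta$ is fixed by $\rho(\Delta_S)$. A section $s'$ that agrees with $s$ on $\Delta_S$ equals $s$.*

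*Proof.* A fixed element centralizes $\Delta^\circ$, so it is trivial by slimness. For $\tau\in\Pi_S$, the element $s(\tau)^{-1}s'(\tau)\in\Delta$ commutes with $s(\Delta_S)$, because $\Delta_S$ is normal in $\Pi_S$. Hence it is trivial. ∎

**Lemma 3.2.** *If some $y\in C(F)$ lifts to every $C_n^\circ(F)$, then $s$ is geometric. In particular, we may replace $S$ by a dense open subset.*

*Proof.* Let $S'$ be the normalization of the closure of $y$ in $\bar C$. By normality, the finite map $S'\to\bar C$ lifts to every $C_n$.

Suppose a geometric fibre $S'_x$ contained an integral curve. That curve would be finite over $\bar C_x$ and would factor through covers $C_{n,x}$ of unbounded degree, which is impossible. So $S'\to S$ is finite and birational, hence an isomorphism. We obtain $\sigma:S\to\bar C$ lifting to every $C_n$.

The pullback under $\sigma$ of the divisor of cusps is an effective Cartier divisor. Each of its nonzero multiplicities is at least the smallest cuspidal ramification index of $C_n\to\bar C$, for every $n$. So this divisor is zero, and $\sigma\in C(S)$ induces $s$.

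Finally, largeness is preserved on a dense open subset $U$, because $\Delta_U\to\Delta_S$ is surjective. ∎

**Lemma 3.3.** *Let $K'\supset K$ be sub-$p$-adic. If $s_{K'}$ is geometric, so is $s$.*

*Proof.* Geometric fundamental groups, and hence largeness, are unchanged by extension of the base field. Let $\sigma$ induce $s_{K'}$, and let $\tau\in\operatorname{Aut}(\overline{K'}/K)$. Both $\sigma$ and $\tau\sigma$ lift to every $C_n^\circ$ over $\overline{K'}$, and both are defined over a finite extension $L$ of $K'$.

After conjugation, their sections agree with $s_L$ on $\Delta_S$, and hence everywhere by Lemma 3.1. Uniqueness gives $\tau\sigma=\sigma$. Thus $\sigma$ is defined over $K$. It induces $s$, again by Lemma 3.1. ∎

**Lemma 3.4.** *It suffices to prove Theorem B under the following assumption.*

$(*)$ *$K=k$, the variety $S$ is smooth with étale coordinates $t_1,\dots,t_d$, and $S(k)\neq\emptyset$.*

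*Proof.* By Lemmas 3.2 and 3.3, this case implies the theorem for all normal varieties over finite extensions of $\mathbb Q_p$.

In general, the same lemmas let us assume that $K=k(B)$ for a smooth $k$-variety $B$, and that $S$ is a hyperbolic polycurve over $K$. For the latter, use Artin's elementary fibrations and remove further divisors. After shrinking $B$, spread out to a hyperbolic polycurve $\mathcal S\to B$ and a hyperbolic curve $\mathcal C\to\mathcal S$. Let $\Pi'$ be the middle group of (1) for $\mathcal C\to\mathcal S$, so that $\Pi=\Pi'\times_{\Pi_{\mathcal S}}\Pi_S$.

By (F1), the kernel $I$ of the surjection $\Pi_S\to\Pi_{\mathcal S}$ meets $\Delta_S$ trivially. Both subgroups are normal, so they commute. The composite $\Pi_S\xrightarrow{s}\Pi\to\Pi'$ therefore sends $I$ to elements of $\Delta$ fixed by $\rho(\Delta_S)$. These are trivial by Lemma 3.1.

So $s$ comes from a section over $\mathcal S$. That section is large over $k$, because $\Delta_S$ maps into $\pi_1(\mathcal S_{\bar k})$. It is therefore geometric, and so is $s$. ∎

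## 4. Sections of a single $p$-adic curve

Let $Z/k$ be a smooth proper curve of genus $g\ge2$ with Jacobian $J$. Put $T=T_pJ$ and $V=V_pJ$. Let $s_Z$ be a section of the geometrically pro-$p$ fundamental group $\Pi_Z^{(p)}$. The geometric part of this group has abelianization $T$, and
$$u(\delta\,s_Z(\tau))=[\delta]\in T$$
is a cocycle. Its pullback to a closed point $y$ is a class $u(y)\in H^1(k(y),T)$. Call $s_Z$ *de Rham* if $u(y)$ maps into $H^1_g(k(y),V)$ for some closed point $y$.

**Lemma 4.1.** *Suppose $s_Z$ is de Rham.*

1. *There are a finite morphism $j:Z\to J$ and an integer $N\ge1$ with $\kappa(j(y))=Nu(y)$ for all closed points $y$.*
2. *$Z$ has a closed point of degree prime to $p$.*

*Proof.* Put $j_0(y)=[(2g-2)y-K_Z]$. Let $c\in H^1(k,T)$ be the class of the section $j_{0*}s_Z$ of $\Pi_J^{(p)}=T\rtimes G_k$. Then
$$\kappa(j_0(y))=(2g-2)u(y)+c.$$
Membership in $H^1_g$ can be checked after a finite extension, so $c$ maps into $H^1_g(k,V)$. By (H4), $N_1c=\kappa(a)$ for some integer $N_1\geq1$ and some $a\in J(k)$. Put $j=N_1j_0-a$. Then $j_*s_Z$ is conjugate to the zero section, and part 1 holds with $N=N_1(2g-2)$.

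The cohomology of $Z$ and of $J$ with coefficients in $\mu_{p^m}$ is computed by their geometrically pro-$p$ fundamental groups. So we have a homomorphism
$$s_Z^*c_1:\operatorname{Pic}(Z)\to H^2(k,\mathbb Z_p(1))=\mathbb Z_p,$$
and it kills $j^*\operatorname{Pic}(J)$. The quotient $\operatorname{Pic}(Z)/j^*\operatorname{Pic}(J)$ is torsion, since $j^*$ is an isogeny on $\operatorname{Pic}^0$ and ample bundles pull back to bundles of positive degree. Hence $s_Z^*c_1=0$.

Suppose $\beta\in H^2(k,\mu_p)$ dies in $\operatorname{Br}(Z)$. Its pullback to $H^2(Z,\mu_p)$ is then a Chern class, and applying $s_Z^*$ gives $\beta=0$. By the theorem of Roquette and Lichtenbaum [Li], the order of $\ker(\operatorname{Br}k\to\operatorname{Br}Z)$ is the greatest common divisor of the degrees of closed points. This proves part 2. ∎

**Lemma 4.2.** *There is a constant $c_k$ such that, for every finite extension $k'/k$ of degree prime to $p$ and every $b\in\mathbb C_p(1)$,*
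$$|b|\le c_k\sup_{\tau\in G_{k'}}|\tau b-b|.$$

*Proof.* By Tate [T], $H^0(k,\mathbb C_p(1))=H^1(k,\mathbb C_p(1))=0$. The open mapping theorem then gives such a constant $c$ for $k'=k$.

In general, call the supremum $\varepsilon$. Let $(a_i)$ be a basis of $\mathcal O_{k'}$ over $\mathcal O_k$. Since $k'/k$ is tame, the trace-dual basis satisfies $|a_i^*|\le|\varpi|^{-1}$, where $\varpi$ is a uniformizer of $k$. Put $b_i=\sum_\sigma\sigma(a_ib)$, where $\sigma$ runs through representatives of $G_k/G_{k'}$ that include $1$.

Elements of $G_k$ move $b_i$ by at most $\varepsilon$, so $|b_i|\le c\varepsilon$. Since $b=\sum_ia_i^*b_i$, we may take $c_k=c|\varpi|^{-1}$. ∎

**Proposition 4.3.** *Suppose $s_Z$ is de Rham. Suppose that for every $m$ there is a closed point $y_m$ of degree prime to $p$ such that $u(y_m)$ vanishes in $H^1(k(y_m),T/p^m)$. Then $u(y)$ is torsion for some closed point $y$.*

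*Proof.* Let $k^\sharp$ be the fixed field of a Sylow pro-$p$ subgroup of $G_k$. We may regard $y_m$ as a point of $Z(k_m)$, with $k_m\subset k^\sharp$ finite over $k$. We first show that a subsequence converges in $Z(\mathbb C_p)$.

*Step 1: a coboundary.* Cover $Z^{\rm an}$ by finitely many connected affinoids, each with a toric chart and with a global 1-form that vanishes nowhere on it. Passing to a subsequence, assume that all $y_m$ lie in one such affinoid $U$, and in one geometric component of it. Choose linearly independent global forms $\omega_1,\omega_2$ with $\omega_2$ nowhere zero on $U$. Then $h=\omega_1/\omega_2$ is a nonconstant rational function, regular on $U$.

Let $\lambda_i:T\to\mathbb C_p(1)$ correspond to $\omega_i$ under (H5), and put $\chi_i=\lambda_i\circ u$. The cocycle $\chi_i$ defines a class in $H^1(Z^{\rm an}_{\text{proét}},\hat{\mathcal O}(1))$. Its image under $\mathrm{HT}$ is $\omega_i$, as one checks over $\mathbb C_p$. So the class of $\chi_1-h\chi_2$ vanishes on $U$.

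Let $\tilde U\to U$ be the universal pro-finite étale cover, with group $G$. It is affinoid perfectoid, and $R=\hat{\mathcal O}(\tilde U)$ is the completed union of the rings of functions on the finite covers. We make $R$ a $\mathbb C_p$-algebra compatibly with the chosen geometric component. By the Cartan–Leray sequence, $H^1_{\rm cont}(G,R(1))$ injects into $H^1(U_{\text{proét}},\hat{\mathcal O}(1))$. Hence there is $b\in R(1)$ with
$$\tau b-b=\chi_1(\tau)-h\chi_2(\tau)\qquad(\tau\in G).\tag{2}$$

*Step 2: vanishing at a limit point.* Lift $y_m$ to a $\mathbb C_p$-algebra map $\tilde y_m:R\to\mathbb C_p$. It is equivariant for a decomposition homomorphism $\iota_m:G_{k_m}\to G$. By hypothesis there is $v_m\in T$ with
$$u(\iota_m\tau)\equiv\tau v_m-v_m\pmod{p^mT}.$$
By (2), the group $G_{k_m}$ moves
$$\tilde y_m(b)-\lambda_1(v_m)+h(y_m)\lambda_2(v_m)$$
by $O(|p|^m)$, with a constant independent of $m$. By Lemma 4.2 these elements tend to $0$.

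Pass to a subsequence with $v_m\to v$, and put $b'=b-\lambda_1(v)+h\lambda_2(v)$. Then $\tilde y_m(b')\to0$. Let $\xi$ be a cluster point of $(\tilde y_m)$ in the compact Berkovich spectrum of $R$. Then $b'(\xi)=0$. Let $\eta$ be the image of $\xi$ in the Berkovich curve $Z^{\rm an}_{\mathbb C_p}$, and let $\mathscr H$ be its completed residue field.

*Step 3: $\eta$ is a $\mathbb C_p$-point.* Suppose not. Then $h(\eta)\notin\mathbb C_p$, because $h:Z\to\mathbb P^1$ is finite.

The image of the decomposition map $G_{\mathscr H}\to G$ fixes $\xi$ and acts trivially on $\mathbb C_p$. For $\tau$ in this image, $\tau b-b=\tau b'-b'$ vanishes at $\xi$. So (2) gives
$$\chi_1(\tau)=h(\eta)\chi_2(\tau).$$
Both $\chi_i(\tau)$ lie in $\mathbb C_p(1)$, so $\chi_2(\tau)=0$. Thus the $\lambda_2(T)$-torsor on $Z_{\mathbb C_p}$ defined by $\chi_2$ is trivial over $\operatorname{Spec}\mathscr H$.

Let $\mathscr K$ be a completed algebraic closure of $\mathscr H$, and put $r=\inf_{a\in\mathbb C_p}|h(\eta)-a|>0$. Around the tautological $\mathscr K$-point of $Z$, choose a closed disc $\mathbb D\subset Z^{\rm an}_{\mathscr K}$ on which $|h-h(\eta)|<r$.

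On $\mathbb D$ we have $|h-a|=|h(\eta)-a|$ for all $a\in\mathbb C_p$. So the image of $\mathbb D$ in $Z^{\rm an}_{\mathbb C_p}$ lies in one fibre of $h$. That fibre is finite and $\mathbb D$ is connected, so the image is $\{\eta\}$. Pullback of rational functions therefore extends to an isometric map $\mathscr H\to\mathcal O(\mathbb D)$.

It follows that the torsor is trivial on $\mathbb D$. Functoriality of $\mathrm{HT}$ gives $\omega_2|_{\mathbb D}=0$, a contradiction.

*Step 4: the limit is algebraic.* The Berkovich topology induces the usual topology on $Z(\mathbb C_p)$. So a subsequence of $(y_m)$ converges to a point $y\in Z(\mathbb C_p)$.

By Lemma 4.1, $j(y_m)=p^mz_m$ with $z_m\in J(k^\sharp)$. The logarithm $J(\mathbb C_p)\to\operatorname{Lie}J\otimes\mathbb C_p$ is continuous and Galois equivariant, and its kernel is the torsion subgroup.

For $k'\subset k^\sharp$ finite over $k$, the normalized trace $\mathrm{tr}_{k'}:k^\sharp\to k'$ has norm at most 1, because all degrees involved are prime to $p$. These maps extend to the completion of $k^\sharp$, where they converge pointwise to the identity as $k'$ grows. Taking traces in $J$ shows that $\mathrm{tr}_{k'}\log z_m$ lies in the compact $\mathbb Z_p$-module $\log J(k')$. Hence
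$$\mathrm{tr}_{k'}\log j(y)=\lim_m p^m\,\mathrm{tr}_{k'}\log z_m=0$$
for every $k'$. So $\log j(y)=0$ and $j(y)$ is torsion. Since $j$ is finite, $y\in Z(\bar k)$. Finally, $Nu(y)=\kappa(j(y))$ is torsion. ∎

## 5. The tautological extensions

In §§5–7, $s$ is a large section and $(*)$ holds.

Let $T_n$ be the $p$-adic Tate module of the Jacobian of a geometric fibre of $C_n$. It is a quotient of $N_n$. Put $V_n=T_n[1/p]$, a local system on $S$. The cocycle
$$u_n(\delta\,s(\tau))=[\delta]\qquad(\delta\in N_n,\ \tau\in\Pi_S)$$
kills cuspidal inertia. So it defines an extension of local systems on $C_n$:
$$0\to\pi^*V_n\to E_n\to\mathbb Q_p\to0.$$
For $n\ge m$, the natural map $V_n\to V_m$ extends to a map from $E_n$ to the pullback of $E_m$ that is the identity on $\mathbb Q_p$.

**Proposition 5.1.** *Each $E_n$ is de Rham. For every $x\in S(k)$, the stalk of $E_n$ splits at some closed point of $C_{n,x}$.*

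*Proof.* Put $Z=C_{n,x}$ and $V=V_n$. Let $s_x$ be the section of $\Pi_Z^{(p)}$ obtained from $s$.

Let $\mathfrak n$ be the $\mathbb Q_p$-Lie algebra of the class-3 nilpotent quotient of the pro-$p$ geometric fundamental group of $Z$. By [La], its associated graded is the free Lie algebra on $V$ modulo the symplectic element, truncated above degree 3. The graded pieces are $V$, $W=\wedge^2V/\mathbb Q_p(1)$ and $\mathfrak n^3\ne0$.

Since $g\ge2$, the map $\mathrm{ad}:V\to\operatorname{Hom}(V,W)$ is injective. Since $W$ is irreducible under $\mathrm{Sp}(V)$ and $[V,W]\neq0$, no nonzero element of $W$ commutes with $V$. So the centre of $\mathfrak n$ is $\mathfrak n^3$.

The action $\rho$ induces $r:\Pi_S\to GL(\mathfrak n)$. By largeness, the algebra spanned by $r(\Delta_S)$ contains the unipotent operators $\mathrm{Ad}(\delta)$ for $\delta\in\Delta^\circ\cap N_n$. It therefore contains their logarithms, which span $\mathrm{ad}(\mathfrak n)\cong\mathfrak n/\mathfrak n^3$. By (H3), the extension
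$$0\to W\to\mathfrak n/\mathfrak n^3\to V\to0\tag{3}$$
is de Rham when $G_k$ acts through $s_x$.

Let $y\in Z$ be a closed point. Apply the same argument to the variety $Z_{k(y)}$ and the conjugation action of its fundamental group on $\mathfrak n$. It shows that (3) is also de Rham when $G_{k(y)}$ acts through the section of $y$.

The two extension classes differ by $\mathrm{ad}(u_n(y))$. This class therefore lies in $H^1_g(k(y),\operatorname{Hom}(V,W))$. The injection $\mathrm{ad}$ has a $\mathrm{GSp}(V)$-equivariant retraction, which is in particular Galois equivariant. So $u_n(y)\in H^1_g(k(y),V)$. Thus $s_x$ is de Rham, and $E_n$ is de Rham by (H1).

Given $m$, choose $n'\geq n$ such that $N_{n'}$ maps trivially to $T_n/p^m$. Then $u_n$ modulo $p^m$ vanishes on $C_{n'}$. By what we have just proved and Lemma 4.1, $C_{n',x}$ has a closed point of degree prime to $p$. Let $y_m$ be its image in $Z$. Proposition 4.3 now gives the second assertion. ∎

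Put $\mathcal V_n=\mathcal DV_n$ and $\mathcal E_n=\mathcal DE_n$. We obtain a strictly exact sequence of filtered connections
$$0\to\pi^*\mathcal V_n\to\mathcal E_n\xrightarrow{\ \epsilon\ }\mathcal O\to0.\tag{4}$$
Choose locally a section $w$ of $\mathrm{Fil}\,\mathcal E_n$ with $\epsilon(w)=1$. The map
$$\theta:T_{C_n/S}\to\pi^*(\mathcal V_n/\mathrm{Fil}),\qquad v\mapsto\nabla_vw,$$
is independent of $w$, because vertical derivatives preserve $\pi^*\mathrm{Fil}\,\mathcal V_n$.

**Lemma 5.2.**

1. *The connection $\mathcal V_n$ is semisimple on every connected finite étale cover of $S$.*
2. *The map $\theta$ vanishes nowhere.*

*Proof.* Let $Z=C_{n,x}$ be a closed fibre, of genus $g$. Since $u_n$ maps $\Delta_Z$ onto $T_n$, the space of $\Delta_Z$-invariant functionals on $E_n$ is one-dimensional. By (H1), every horizontal functional on $\mathcal E_n|_Z$ is a multiple of $\epsilon$.

The dual of (4) gives a horizontal connecting map $\mathcal V_n^\vee\to\mathcal H^1_{\rm dR}(C_n/S)$. By the previous paragraph it is injective on closed fibres. Both bundles have rank $2g$, so it is an isomorphism. Gauss–Manin connections of smooth projective families are semisimple. Over $\mathbb C$ this follows from regularity and [D, 4.2.6], and semisimplicity descends along field extensions. This proves part 1.

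For part 2, consider
$$\theta^\vee:(\mathcal V_{n,x}/\mathrm{Fil})^\vee\to H^0(Z,\Omega^1).$$
We have $\mathcal E_n/\mathrm{Fil}=\pi^*(\mathcal V_n/\mathrm{Fil})$. So an element $\lambda$ of the source defines a functional on $\mathcal E_n|_Z$ that kills $w$ and restricts to $\lambda$ on $\mathcal V_{n,x}$. If $\theta^\vee\lambda=0$, this functional is horizontal, and hence $\lambda=0$.

Thus $\theta^\vee$ is an injection between spaces of dimension $g$, so it is bijective. The canonical system of $Z$ has no base points, which proves part 2. ∎

## 6. Null points

A *differential field* will mean an extension $M$ of $F=k(S)$ with derivations $\partial_1,\dots,\partial_d$ extending the $\partial/\partial t_i$. All $M$-points of $S$-schemes are taken over $\operatorname{Spec}M\to\operatorname{Spec}F\to S$. The pullback of a connection to such a point is an $M$-vector space with operators $\nabla_1,\dots,\nabla_d$ satisfying the Leibniz rule.

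Let $\mathcal F$ be such a pullback of $\mathcal DE$, where $E$ is a de Rham extension of $\mathbb Q_p$. It comes with a map $\epsilon:\mathcal F\to M$. Call $\mathcal F$ **null** if $\mathrm{Fil}\,\mathcal F$ contains a $\nabla$-stable subspace on which $\epsilon$ is nonzero. Call $y\in C_n(M)$ null if $y^*\mathcal E_n$ is null.

*Nullity is unaffected by extension of differential fields.* Indeed, the largest stable subspace of $\mathrm{Fil}\,\mathcal F$ is the eventual value of the sequence
$$\mathcal F^{(0)}=\mathrm{Fil}\,\mathcal F,\qquad\mathcal F^{(r+1)}=\ker\Big((\nabla_i)_i:\mathcal F^{(r)}\to(\mathcal F/\mathcal F^{(r)})^d\Big),$$
and the displayed maps are $M$-linear.

**Proposition 6.1 (existence).** *For every $n$ there are a differential field $M$, a point $y\in C_n(M)$, and a vector $e\in\mathrm{Fil}\,y^*\mathcal E_n$ with $\epsilon(e)=1$ and $\nabla_ie=0$ for all $i$.*

*Proof.* For $k'\subset\bar k$ finite over $k$, let $\Sigma(k')\subset C_n(k')$ be the set of points at which $E_n$ splits. For $y\in\Sigma(k')$, a Galois invariant lift of $1$ gives a vector
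$$e_y\in D_{\rm cris}(E_{n,y})^{\varphi=1}\cap\mathrm{Fil}\,D_{\rm dR}(E_{n,y}).$$
By (H4), $e_y$ is the only element of $D_{\rm cris}(E_{n,y})^{\varphi=1}$ with $\epsilon=1$.

Fix $y_0\in\Sigma(k')$. On a small closed polydisc $U$ over $k'$ around $y_0$, the connection $\mathcal E_n$ has a horizontal basis. Let $e$ be the horizontal section with $e(y_0)=e_{y_0}$. Then $\epsilon(e)=1$, and (H2) gives $e(y)=e_y$ for all $y\in\Sigma(k')\cap U$. So the image $\bar e$ of $e$ in $\mathcal E_n/\mathrm{Fil}=\pi^*(\mathcal V_n/\mathrm{Fil})$ vanishes on $\Sigma(k')\cap U$.

The section $\bar e$ is represented by $e-w$, so its vertical derivative is $-\theta$. Trivialize $\mathcal V_n/\mathrm{Fil}$ near $\pi(y_0)$. By Lemma 5.2, some coordinate of $\bar e$ has nonzero vertical derivative at $y_0$. The implicit function theorem gives a closed polydisc $B\subset S_{k'}^{\rm an}$ around $\pi(y_0)$ and an analytic section $f:B\to U$ of $\pi$ whose image contains all zeros of $\bar e$ near $y_0$. Hence a neighbourhood of $y_0$ in $\Sigma(k')$ projects into the compact set
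$$\{x\in B(k'):\bar e(f(x))=0\}.\tag{5}$$

There are countably many fields $k'$, and each $\Sigma(k')$ is second countable. By Proposition 5.1, countably many sets (5) cover the nonempty locally compact space $S(k)$. By Baire's theorem, one of them contains a neighbourhood in $S(k)$ of some point $x_0$.

For the corresponding $f$ and $e$, the Taylor series of $\bar e\circ f$ at $x_0$ vanishes on an open subset of $k^d$, so it is zero. Take $M=\operatorname{Frac}k'[[t_1-t_1(x_0),\dots,t_d-t_d(x_0)]]$, the point defined by $f$, and the vector $f^*e$. ∎

Put $\Gamma_n=N_0/N_n$. Let $S_n\to S$ be the connected finite étale cover defined by the kernel of $\Pi_S\to\operatorname{Aut}(\Gamma_n)$. We regard $S_n$ as a variety over its field of constants. Over $S_n$, the cover $C_n\to C_0$ is Galois with group $\Gamma_n$.

**Proposition 6.2 (uniqueness).** *Let $M$ be an algebraically closed differential field, and fix an $M$-point of $S_n$. Let $\gamma\in\Gamma_n$ and $y\in C_n(M)$. If $y$ and $\gamma y$ are both null, then $\gamma=1$.*

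*Proof.* We work over $S_n$. Lift $\gamma$ to $\tilde\gamma\in N_0$, with conventions such that the deck transformation $\gamma$ induces conjugation by $\tilde\gamma$. For $\delta\in N_n$ and $\tau\in\Pi_{S_n}$,
$$\tilde\gamma\,\delta s(\tau)\,\tilde\gamma^{-1}=(\tilde\gamma\delta\tilde\gamma^{-1})\cdot\big(\tilde\gamma\,\rho(\tau)(\tilde\gamma)^{-1}\big)\cdot s(\tau).$$
Hence
$$\gamma^*u_n=\gamma\circ u_n+\pi^*c,\qquad c(\tau)=\big[\tilde\gamma\,\rho(\tau)(\tilde\gamma)^{-1}\big],\tag{6}$$
where $c$ is a $V_n$-valued cocycle on $\Pi_{S_n}$.

Suppose $\gamma\neq1$. Automorphisms of a curve of genus at least 2 act faithfully on its Jacobian. So $V'=(\gamma-1)V_n$ is the rational Tate module of a nonzero abelian scheme. Since $\gamma$ has finite order, $V'$ is a direct summand of $V_n$ on which $\gamma-1$ is invertible.

Let $Q$ be the extension of $\mathbb Q_p$ by $V'$ on $S_n$ with cocycle $(\gamma-1)c$. By (6), the map $(v_1,v_2)\mapsto(\gamma-1)(v_1-\gamma v_2)$ extends to a surjection
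$$\gamma^*E_n\times_{\mathbb Q_p}E_n\longrightarrow\pi^*Q\tag{7}$$
over $\mathbb Q_p$. So $Q$ is de Rham, by (H1). Put $\mathcal Q=\mathcal DQ$ and $\mathcal V'=\mathcal DV'$. We compare maps $Q\to V'$ with maps $\mathcal Q\to\mathcal V'$.

*Every $\Delta_{S_n}$-equivariant map $\alpha:Q\to V'$ kills $V'$.* Let $\delta\in\Delta^\circ\cap N_n$. Choose $\tau\in\Delta_S$ such that $\rho(\tau)$ is conjugation by $\delta$. Then $\tau\in\Delta_{S_n}$, it acts trivially on $V_n$, and $c(\tau)=(\gamma-1)[\delta]$. For $q\in Q$ lifting $1$, we get
$$\alpha\big((\gamma-1)^2[\delta]\big)=\alpha(\tau q-q)=\tau\alpha(q)-\alpha(q)=0.$$
The vectors $(\gamma-1)^2[\delta]$ span $V'$, which proves the claim.

*Some horizontal map $\mathcal Q\to\mathcal V'$ does not kill $\mathcal V'$.* Take stable subspaces witnessing the nullity of $\gamma y$ and of $y$. The image of their fibre product under (7) shows that $\mathcal Q\otimes M$ is null. Hence $\mathcal Q$ is already null over the function field of $S_n$.

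Saturating the resulting subspace gives a horizontal subbundle $\mathcal U\subset\mathrm{Fil}\,\mathcal Q$. The map $\epsilon:\mathcal U\to\mathcal O$ is horizontal and nonzero, so it is surjective. Thus $\mathcal V'\to\mathcal Q/\mathcal U$ is surjective. It is nonzero, because $\mathrm{Fil}\,\mathcal V'\ne\mathcal V'$ by (H4). By Lemma 5.2 it has a horizontal section. The composite $\mathcal Q\to\mathcal Q/\mathcal U\to\mathcal V'$ proves the claim.

By the first claim, the geometric invariants of $Q^\vee\otimes V'$ and of $V'$ have the same dimension. By the second,
$$\dim H^0_{\rm dR}(S_n,\mathcal Q^\vee\otimes\mathcal V')>\dim H^0_{\rm dR}(S_n,\mathcal V').$$
This contradicts (H1). ∎

## 7. Proof of Theorem B

*Step 1: compatible null points.* For each $n$, choose a field $M_n$ and a pair $(y,e)$ as in Proposition 6.1. Its image at each level $m\le n$ has the same properties.

Let $M^*$ be an ultraproduct of the $M_n$ for a nonprincipal ultrafilter. It is a differential field. At a fixed level, the conditions on $(y,e)$ are given on finitely many affine charts by polynomial equations over $F$ in the coordinates and their first derivatives. They therefore pass to the ultraproduct.

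We obtain compatible points $y_m\in C_m(M^*)$, for all $m\ge0$, and horizontal vectors $e_m\in\mathrm{Fil}\,y_m^*\mathcal E_m$ with $\epsilon(e_m)=1$. In particular, every $y_m$ is null.

*Step 2: a finitely generated differential field.* Let $P\to C_0$ be the affine bundle of vectors in $\mathrm{Fil}\,\mathcal E_0$ with $\epsilon=1$. Let $w$ be its tautological section. Then $\nabla w$ is a 1-form on $P$ with values in the pullback of $\mathcal V_0$.

On $T_{P/C_0}$ this form is the inclusion of $\mathrm{Fil}\,\mathcal V_0$. On the quotient $T_{P/S}/T_{P/C_0}$ it induces $\theta$. By Lemma 5.2, it is injective on $T_{P/S}$ at every point.

Let $M\subset M^*$ be the residue field of the point $(y_0,e_0)\in P(M^*)$. It is a finitely generated field extension of $F$. The derivation $\partial_i$ defines a tangent vector $v_i\in T_P\otimes M^*$ at this point. This vector lifts $\partial/\partial t_i$ and satisfies $(\nabla w)(v_i)=\nabla_ie_0=0$.

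These conditions are linear equations with coefficients in $M$. By the injectivity just proved, they have only one solution. So $v_i$ is defined over $M$, which means that $\partial_iM\subset M$.

*Step 3: every $y_m$ is defined over $M$.* Let $\bar M$ be the algebraic closure of $M$ in an algebraic closure of $M^*$. Derivations extend uniquely to algebraic extensions. Each $y_m$ lies in $C_m(\bar M)$ and is null over $\bar M$.

The fibres of $C_m(\bar M)\to C_0(\bar M)$ are $\Gamma_m$-orbits. By Proposition 6.2, $y_m$ is the only null point above $y_0$, and its stabilizer in $\Gamma_m$ is trivial. The group $\operatorname{Gal}(\bar M/M)$ commutes with the derivations, so it preserves nullity. It therefore fixes $y_m$, and $y_m\in C_m(M)$.

Points above a cusp of $C_0$ have nontrivial stabilizer for large $m$. So $y_m\in C_m^\circ(M)$ for all $m$.

*Step 4: algebraicity.* Since $M$ is finitely generated, the algebraic closure $F'$ of $F(y_0)$ in $M$ is finite over $F(y_0)$. It contains every $F(y_m)$. If $y_0$ were the generic point of the curve $C_{0,F}$, then $[F(y_m):F(y_0)]=|\Gamma_m|$ would be unbounded. So $y_0$ is a closed point of $C_{0,F}$, and $F'/F$ is finite.

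*Step 5: descent.* Replace $F'$ by its Galois closure over $F$, and let $\tau\in\operatorname{Gal}(F'/F)$. Both $y_m$ and $\tau y_m$ lift to $C_n^\circ(F')$ for every $n\ge m$. So both induce the section of $C^\circ_{m,F'}$ given by $s$. By (F2), $\tau y_m=y_m$.

Thus $y_m\in C_m^\circ(F)$ for all $m$, and $s$ is geometric by Lemma 3.2. Together with Lemma 3.4, this proves Theorem B. ∎

## 8. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* We use induction on $\dim Y$. The case $Y=\operatorname{Spec}K$ is trivial. Write $Y$ as a hyperbolic curve over $Y'$, where $Y'$ is a hyperbolic polycurve or $\operatorname{Spec}K$. Put $\Delta=\ker(\Pi_Y\to\Pi_{Y'})$.

Let $\phi:\Pi_X\to\Pi_Y$ be an open homomorphism over $G_K$. By induction, after conjugation, $\phi$ lifts $f'_*$ for a morphism $f':X\to Y'$. Put $C=X\times_{Y'}Y$. By (F1),
$$\Pi_C=\Pi_X\times_{\Pi_{Y'}}\Pi_Y,$$
so $s=(\mathrm{id},\phi)$ is a section of $\Pi_C\to\Pi_X$.

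The subgroup $\Delta^\circ=\Delta\cap\operatorname{im}\phi$ is open in $\Delta$, and its preimage under $\phi$ lies in $\Delta_X$. So $s$ is large. Theorem B gives a section of $C\to X$, and hence a morphism $f:X\to Y$ inducing $\phi$.

Suppose $f_1$ and $f_2$ both induce $\phi$. By induction they lie over the same $f'$. Choose representatives $f_{1*}$ and $f_{2*}$ lifting the same $f'_*$. They are conjugate by an element of $\Delta_Y$ whose image in $\Delta_{Y'}$ centralizes the open subgroup $f'_*(\Delta_X)$. By slimness that element lies in $\Delta$. Uniqueness in Theorem B gives $f_1=f_2$. ∎

*Proof of Corollary C.* For part 1, apply Theorem A to an isomorphism and to its inverse. By uniqueness, the two resulting morphisms are mutually inverse.

For part 2, Theorem A gives a morphism $f$ inducing the homomorphism. Hyperbolic polycurves in characteristic zero are $K(\pi,1)$ varieties (see [C, §2]), so the map in question is $f^*$ on $H^{2n}(Y_{\bar K},\mathbb Q_\ell)$.

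If $f$ is not dominant, this map factors through $H^{2n}$ of a variety of dimension less than $n$, which is zero. If $f$ is dominant, and $h_X,h_Y$ are ample classes, then $f^*(h_Y^n)\cdot h_X^{\dim X-n}>0$. So the map is nonzero. ∎
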